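# On the Turaev–Viro invariants of once-punctured torus bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Chen–Yang volume conjecture for every hyperbolic once-punctured torus bundle. We also find the leading asymptotics of the modulus of the relative Reshetikhin–Turaev invariants of these bundles at small cone angles, including the 1-loop constant. We start from the observation of Garoufalidis–Yu that traces of cyclic intertwiners are state sums built from Neumann–Zagier data. A fixed point formula expresses each Reshetikhin–Turaev invariant by two such sums, and Morse theory determines their growth.

**Contents.** 1. Introduction. 2. Invariants. 3. State sums and Neumann–Zagier data. 4. Asymptotics. 5. Descendants and the upper bound.

## 1. Introduction

Chen and Yang [CY] observed that the Turaev–Viro invariants $TV_r(M)$, evaluated at $q=e^{2\pi i/r}$ for odd $r$, appear to grow exponentially. They proposed the following.

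**Conjecture 1.1.** For every hyperbolic 3-manifold $M$ of finite volume,
$$\lim_{r\to\infty,\ r\text{ odd}}\frac{2\pi}{r}\log TV_r(M)=\mathrm{Vol}(M).$$

The known cusped cases include the figure-eight knot and the Borromean rings [DKY], fundamental shadow links [BDKY], Whitehead chains [Wo], and fillings of one component of the Whitehead link [CZ]. The known closed cases include fillings of the figure-eight knot [Oh, WY3] and, recently, long integral fillings of fundamental shadow links [Sh, MWYY]. In each case the manifold is an explicit model or a Dehn filling of one. For once-punctured torus bundles, to our knowledge, the conjecture was known only for special monodromies, such as those coming from the figure-eight knot and the Whitehead link.

**Theorem 1.2.** Conjecture 1.1 holds for all hyperbolic once-punctured torus bundles.

Such a bundle $M$ has monodromy $\pm\varphi$, where $\varphi=\varphi_1\cdots\varphi_N$ is a word in $L$ and $R$ containing both letters. For $1\le d\le (r-1)/2$, let $\mathsf V_d$ be the $SO(3)$ TQFT space of a torus with one point coloured $r-1-2d$. It has dimension $d$. By [DKY, Thms. 2.9 and 3.1] and the TQFT trace formula,
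$$TV_r(M)=2^{b_2(M;\mathbb Z/2)}\sum_d|\mathrm{tr}(\varphi|\mathsf V_d)|^2 .$$
So Theorem 1.2 follows from the next two results, the first applied with $d=\lfloor r/4\rfloor$.

**Theorem 1.3.** There is $\theta_0>0$, depending on $\varphi$, such that uniformly for $\theta=8\pi d/r-2\pi$ in $(-\theta_0,\theta_0)$,
$$|\mathrm{tr}(\varphi|\mathsf V_d)|=\Big|\det\Big(Q+2\,\mathrm{diag}\frac{z_j}{1-z_j}\Big)\Big|^{-1/2}e^{\frac{r}{4\pi}\mathrm{Vol}(M_\theta)}\big(1+O(1/r)\big).$$
Here $M_\theta$ is the cone structure in which the boundary of the fibre has logarithmic holonomy $i\theta$, the $z_j$ are the shapes of its layered triangulation, and $Q$ is the Neumann–Zagier matrix defined in (3.5).

**Theorem 1.4.** We have $\limsup_r\frac{4\pi}{r}\log\max_d|\mathrm{tr}(\varphi|\mathsf V_d)|\le\mathrm{Vol}(M)$.

Theorem 1.3 proves the volume part of the Wong–Yang conjecture [WY1] for these bundles at small cone angles. The figure-eight case is in [WY2]. We do not compute the phase.

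The idea we borrow is due to Garoufalidis and Yu [GY]. They factor the Bonahon–Wong–Yang intertwiner [BWY] into Fourier and diagonal matrices, and recognize its trace as a state sum whose quadratic form is the Neumann–Zagier matrix of $M$. Asymptotics of such traces were studied for $LR$ in [BWY, PW], and under technical conditions for four-punctured spheres in [Pa]. To reach the Turaev–Viro invariants we add three steps.

- **A fixed point formula.** The space $\mathsf V_d$ sits inside a family of cyclic representations parametrized by $\mathbb P^1$. Its character is a weighted sum of the cyclic traces at the two fixed points of $\varphi$. The weights remove all but one of the saddle points over the complete structure, so no cancellation can occur.

- **Morse theory for state sums.** We turn a state sum into an integral over a cycle, and push the cycle down to a critical level. Volume rigidity then replaces explicit contour estimates.

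- **Descendants.** At large cone angles we do not control the critical points at infinity. We avoid them by passing to generic descendants, and show that this costs an arbitrarily small exponential factor.

## 2. Invariants

In this section we give a polynomial model of $\mathsf V_d$ and compare it with the cyclic representations. Throughout, $r$ is odd and
$$q^s=e^{2\pi is/r},\qquad A=q^{1/2},\qquad P=q^d,\qquad \kappa_j=A^{2j+1}+A^{-2j-1}.$$

### 2.1. Quantum representations of the one-holed torus

We recall some standard facts [BHMV]. Fix two curves on the torus that meet once, with curve operators $K$ and $K'$. Each has simple spectrum $\kappa_0,\dots,\kappa_{d-1}$ on $\mathsf V_d$. The eigenvalue $\kappa_j$ corresponds to the even one of the colours $\frac{r-3}2-j$ and $\frac{r-1}2+j$. The Dehn twist acts on that eigenspace by $q^{j(j+1)/2}$, up to a phase independent of $j$.

The letters $L$ and $R$ are the twist along the first curve and the inverse twist along the second. The elliptic involution acts by a scalar. So the sign of the monodromy affects neither the modulus of the trace nor the volume, and we take it to be $+$.

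Let $Z$ be the operator of a curve meeting the first curve once, and $Z^\pm$ the operators of its two twisted images. The Kauffman relation gives
$$KZ=AZ^++A^{-1}Z^-,\qquad ZK=A^{-1}Z^++AZ^-. \tag{2.1}$$
Applying this to $Z=K'$ and to $Z=K'^+$ gives
$$K^2K'-(q+q^{-1})KK'K+K'K^2=-(q-q^{-1})^2K'. \tag{2.2}$$

**Lemma 2.1.** Let $K,K'$ be $d\times d$ matrices with spectrum $\kappa_0,\dots,\kappa_{d-1}$. Suppose they satisfy (2.2), and also (2.2) with $K,K'$ exchanged. Then the trace of any polynomial in $K,K'$ is the same as on $\mathsf V_d$.

*Proof.* Diagonalize $K$. Then (2.2) reads $(\kappa_i-\kappa_{j-1})(\kappa_i-\kappa_{j+1})K'_{ij}=0$. Since $\kappa_{-1}=\kappa_0>\kappa_1>\dots>\kappa_d$, the matrix $K'$ is tridiagonal and its only nonzero diagonal entry can be $K'_{00}=\sum_j\kappa_j$.

Put $\pi_j=K'_{j,j+1}K'_{j+1,j}$ and $\pi_{d-1}=0$. For $j\ge1$, the diagonal of the exchanged relation gives
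$$\pi_j(\kappa_j-\kappa_{j+2})+\pi_{j-1}(\kappa_j-\kappa_{j-2})=-(q-q^{-1})^2\kappa_j .$$
This determines all $\pi_j$ by downward induction. Traces of words depend only on the $\kappa_j$, the $\pi_j$ and $K'_{00}$. ∎

### 2.2. A polynomial model

Let $\mathcal P_d\subset\mathbb C[x]$ be the polynomials of degree less than $d$. Define
$$Lx^j=p_j:=\prod_{i=1}^j(A+q^ix),\qquad J_df(x)=x^{d-1}f(-1/x),\qquad R_d=J_dL^{-1}J_d^{-1}.$$
These operators preserve $\mathcal P_d$. They belong to the family of $q$-Pascal matrices of Albeverio–Kosyak [AK]. As $q\to1$ they give the symmetric powers found in [Sa]. Put
$$\chi_d=\mathrm{tr}(\varphi_N\circ\dots\circ\varphi_1|\mathcal P_d).$$

Let $Uf=xf$ and $Vf(x)=f(qx)$, and set
$$Y_+=(1+AU)V,\qquad Y_-=(1-A^{-1}U)V^{-1},\qquad K=U^{-1}(Y_+-Y_-).$$
Evaluation on monomials gives
$$LU=AY_+L,\qquad LY_-=-AUL, \tag{2.3}$$
$$J_dUJ_d^{-1}=-U^{-1},\qquad J_dVJ_d^{-1}=q^{d-1}V^{-1}, \tag{2.4}$$
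and hence
$$K':=J_dKJ_d^{-1}=A^{-1}PY_-+AP^{-1}Y_+ . \tag{2.5}$$

**Proposition 2.2.** We have $|\chi_d|=|\mathrm{tr}(\varphi|\mathsf V_d)|$.

*Proof.* We have $Kx^j=\kappa_jx^j+(q^j-q^{-j})x^{j-1}$. From $Y_+p_j=A^{-1}p_{j+1}$ and $Y_-p_j=(A-A^{-1}x^2)p_{j-1}$ we get the same formula with $p_j$ in place of $x^j$. So $L$ commutes with $K$. Both are triangular, so $L$ acts by $q^{j(j+1)/2}$ on the $\kappa_j$-eigenspace.

Write $Z^\pm=L^{\pm1}ZL^{\mp1}$. By (2.3), $U^+=AY_+$ and $U^-=-A^{-1}Y_-$, and (2.1) holds for $Z=U$. Relation (2.1) is linear in $Z$ and invariant under conjugation by $L$. By (2.5) it therefore holds for $K'$ and $K'^+$. This gives (2.2), and conjugation by $J_d$ gives the exchanged relation. Now apply Lemma 2.1. ∎

### 2.3. A fixed point formula

For $\xi\ne0$ let $W_\xi=\mathbb C[x]/(x^r-\xi)$, a cyclic representation of $U$ and $V$. Since $L(x^rf)=(x^r-1)Lf$, we obtain isomorphisms
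$$L:W_\xi\to W_{\xi+1},\qquad J_d:W_\xi\to W_{-1/\xi},\qquad R_d:W_\xi\to W_{\xi/(1+\xi)}$$
for every integer $d$.

The word $\varphi$ thus acts on $\xi$ by a hyperbolic element of $SL_2(\mathbb Z)$. It has two fixed points $\xi^\pm$, both quadratic irrationals. For a fixed point $\xi$, let $\xi=\xi_0,\xi_1,\dots,\xi_N=\xi$ be its orbit under the letters. Put
$$T_d(\xi)=\mathrm{tr}(\varphi_N\circ\dots\circ\varphi_1|W_\xi),\qquad \lambda(\xi)=\prod_{\varphi_j=R}(1+\xi_{j-1})=\prod_{\varphi_j=R}\frac{\xi_{j-1}}{\xi_j}.$$
The number $\lambda(\xi)$ is the automorphy factor at $\xi$. So $\lambda(\xi^+)$ and $\lambda(\xi^-)$ are the two eigenvalues of the monodromy, and their product is $1$.

**Proposition 2.3.** For $1\le d\le(r-1)/2$,
$$\chi_d=\sum_{\xi=\xi^\pm}\frac{T_d(\xi)}{1-\lambda(\xi)^2}. \tag{2.6}$$

*Proof.* Use the basis $x^d,\dots,x^{r-1}$ of $W_\xi/\mathcal P_d$. The matrix of $L$ does not depend on $\xi$. For $j\ge d$ we have $J_dx^j=(-1)^{j+1}\xi x^{r+d-1-j}$. Hence $R_d$ acts on the quotient by $1+\xi$ times a matrix independent of $\xi$.

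It follows that $T_d(\xi)=\chi_d+\lambda(\xi)\chi'_d$, with $\chi_d'$ independent of $\xi$. Finally,
$$\sum_{\xi=\xi^\pm}\frac1{1-\lambda(\xi)^2}=1,\qquad\sum_{\xi=\xi^\pm}\frac{\lambda(\xi)}{1-\lambda(\xi)^2}=0. \tag{2.7}$$
∎

This is an instance of the Atiyah–Bott fixed point formula on $\mathbb P^1$.

## 3. State sums and Neumann–Zagier data

In this section we write $T_d(\xi)$ as a state sum in the manner of [GY], and bound the volumes of its critical points.

### 3.1. The quantum dilogarithm

For $\omega>0$ put $E_\omega(s)=\Phi_{\mathsf b}\big(i\mathsf b(s-\frac{1+\omega}2)\big)$, where $\mathsf b=\omega^{-1/2}$ and $\Phi_{\mathsf b}$ is Faddeev's function. We use the following standard properties [FKV, AnK].

The function $E_\omega$ is meromorphic, with zeros in $(-\infty,0]$ and poles in $[1+\omega,\infty)$. It satisfies
$$E_\omega(s+1)=\frac{E_\omega(s)}{1-e^{2\pi is/\omega}},\qquad E_\omega(s+\omega)=\frac{E_\omega(s)}{1-e^{2\pi is}}. \tag{3.1}$$
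Write $E=E_{r/2}$. Then $E(s)=E_r(s)E_r(s+r/2)$. With $\gamma=E_r(1)/\sqrt r$, we have $|\gamma|=1$ and
$$E_r(s)E_r(1+r-s)=\gamma^2q^{-(s-1)(s-r)/2}.$$
Locally uniformly on $\mathbb C\setminus((-\infty,0]\cup[\frac12,\infty))$,
$$E(rt+\tfrac12)=\exp\Big(\frac r{4\pi i}\mathrm{Li}_2(e^{4\pi it})+O(1/r)\Big), \tag{3.2}$$
where the dilogarithm is continued from the strip $0<\mathrm{Re}\,t<\frac12$. Finally,
$$\int q^{su}E_r(s)\,ds=\frac{E_r(1)\,q^{(1+r)u}}{E_r(u)},$$
where $\mathrm{Re}\,u>0$ and the contour is an upward vertical line with $\frac{1+r}2+\mathrm{Re}\,u<\mathrm{Re}\,s<1+r$.

### 3.2. The state sum

Identify $W_\xi$ with the functions on $\{s:e^{2\pi is}=-\xi\}/r\mathbb Z$ by putting $x=q^{s-1/2}$.

**Lemma 3.1.** There are constants $\gamma_L,\gamma_R$ of modulus one, depending only on $r$, such that the matrices of $L$ and $R_d$ are
$$\begin{aligned}L(s',s)&=\gamma_L\,r^{-1/2}E_r(s'+\tfrac r2)\,q^{ss'-s'-rs/2}\,E_r(s),\\ R_d(s',s)&=\gamma_R\,r^{-1/2}E_r(s'+\tfrac r2)\,q^{(s'-s)^2/2+(d-1/2)(s'-s)}\,E_r(s).\end{aligned} \tag{3.3}$$

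*Proof.* We use the residue method of [GK]. Put $X=e^{2\pi is}$ and $Y=e^{2\pi iu}$. The function
$$g(s)=q^{su}E_r(s)\frac{1-X}{X+Y-1}$$
satisfies $g(s+r)-g(s)=q^{su}E_r(s)$. Its only poles between the contour above and its translate by $r$ are at $X=1-Y$. The residue theorem gives
$$\sum_{s \bmod r,\ X=1-Y}q^{su}E_r(s)=\frac{E_r(1)\,Xq^u}{E_r(u)}. \tag{3.4}$$
Both sides obey the same recursion under $u\mapsto u+1$, so the restriction on $\mathrm{Re}\,u$ can be dropped.

Taking $u=s'+r/2+j$ shows that the first kernel, with $\gamma_L=-\gamma^{-1}$, sends $x^j$ to $p_j$. To obtain the second, invert the Fourier matrix $(q^{ss'})$ and conjugate by $J_d$, which acts on points by $s\mapsto1+r/2-s$. Then apply the inversion relation to both dilogarithms. ∎

Up to diagonal factors, these are the kernels $q^{ij}$ and $q^{(i-j)^2/2}$ of [GY], and $d$ plays the role of their descendant index. Multiplying the matrices gives
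$$T_d(\xi)=\gamma_\varphi r^{-N/2}\sum_sF(s),\qquad F(s)=q^{\frac12s^tQs+b\cdot s}\prod_{j}E(s_j).$$
The sum is over $s$ modulo $r$ with $e^{2\pi is_j}=-\xi_j$. The constant $\gamma_\varphi$ has modulus one, and
$$\tfrac12s^tQs+b\cdot s=\sum_{\varphi_j=L}\Big(s_{j-1}s_j-s_j-\frac{rs_{j-1}}2\Big)+\sum_{\varphi_j=R}\Big(\frac{(s_j-s_{j-1})^2}2+(d-\tfrac12)(s_j-s_{j-1})\Big). \tag{3.5}$$

### 3.3. Layered triangulations

At $A=1$ the operators $U,V$ become coordinates $x,w$. The operators $Y_\pm$ become $y^+=(1+x)w$ and $y^-=(1-x)/w$. By (2.3) and (2.4), the letter $\varphi_j$ induces the birational map $(x_{j-1},w_{j-1})\mapsto(x_j,w_j)$ given by
$$(y_j^+,\,y^-_{j-1})=\begin{cases}(x_{j-1},\,-x_j),&\varphi_j=L,\\(Px_j/x_{j-1},\ P^{-1}x_{j-1}/x_j),&\varphi_j=R.\end{cases} \tag{3.6}$$
Eliminating $w_j$ leaves the equations
$$1-x_j^2=y_j^+y_j^- \tag{3.7}$$
in the variables $x_j$. Their logarithms, with $\log(-1)=-\pi i$, are the saddle point equations of $F$.

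They are also square roots of the gluing equations. The layered triangulation of $M$ has tetrahedra $\Delta_j$, with a pleated torus $S_j$ between $\Delta_{j-1}$ and $\Delta_j$. Give $\Delta_j$ the shape $z_j=x_j^2$ along its two diagonals, and put $\zeta_j=\log z_j-\pi i$ and $\eta=2\log P-\pi i$. List the edges of $S_j$ as the top diagonal of $\Delta_{j-1}$, the bottom diagonal of $\Delta_j$, and the remaining edge. Give them the complex shears
$$\zeta_{j-1},\qquad-\zeta_j,\qquad\eta-\zeta_{j-1}+\zeta_j .$$

One side of $\Delta_j$ is the first or third edge of $S_j$ according as $\varphi_j=L$ or $R$. It is the second or third edge of $S_{j+1}$ according as $\varphi_{j+1}=L$ or $R$. Orient $M$ so that this side has shape $1/(1-z_j)$. Crossing $\Delta_j$ must add $-2\log(1-z_j)$ to its shear, and this condition is twice the logarithm of (3.7). The condition for the other side follows, because the total shear remains $\eta$.

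Thus the squares of (3.7) are the gluing equations, with holonomy $2\eta$ around the puncture. Compare [Gu, §5] and [GY, §3.2].

Let $D$ be the Bloch–Wigner function and $\mathcal V(x)=\sum_jD(x_j^2)$. We quote three facts.

**(G1)** [Gu]. Let $\mathcal A$ be the polytope of $\vartheta\in[0,\pi]^N$ satisfying
$$2\vartheta_j\ge\vartheta_{j-1}+\vartheta_{j+1}\ \text{ if }\varphi_j=\varphi_{j+1},\qquad\vartheta_j\ge|\vartheta_{j+1}-\vartheta_{j-1}|\ \text{ otherwise}.$$
A point of $\mathcal A$ gives $\Delta_j$ nonnegative dihedral angles depending on $\vartheta_{j-1},\vartheta_j,\vartheta_{j+1}$, with angle $\pi-\vartheta_j$ at the diagonals. The total volume has a unique maximum on $\mathcal A$. This is an interior point, and it is the complete structure. Consequently the logarithmic equations with $P=i$ have a solution $x^0$ with $0<\arg x_j^0<\pi/2$ and $\mathcal V(x^0)=\mathrm{Vol}(M)$.

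**(G2)** [Gu, Appendix by Futer]. Let $\varphi_{k+1}\cdots\varphi_{l}$ contain both letters. Layer two copies of each $\Delta_j$, $k<j<l$, on the four-punctured sphere. Fold the two boundary spheres along the edges corresponding to the top diagonal of $\Delta_k$ and the bottom diagonal of $\Delta_l$. The result is a hyperbolic two-bridge link complement. Its volume is twice the maximal volume of these $\Delta_j$, subject to the inequalities of (G1) for $k<j<l$ and to $\vartheta_k=\vartheta_l=\pi$.

**(G3)** [Th, Fr]. For an ideal triangulation of a cusped hyperbolic manifold, every solution of the edge equations in $\mathbb C\setminus\{0,1\}$ has volume at most that of the manifold. Equality forces the holonomy to be discrete and faithful.

### 3.4. Volumes of solutions

We first treat long exact solutions. Extend the word $\varphi$ periodically.

**Lemma 3.2.** Let $\epsilon>0$, and let $m$ be a sufficiently large multiple of $N$. If $P\in\mathbb C^*$ and $x_0,\dots,x_m\in\mathbb C^*$ satisfy (3.7) for $0<j<m$, then
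$$\sum_{0<j<m}D(x_j^2)\le\frac mN\big(\mathrm{Vol}(M)+\epsilon\big).$$

*Proof.* The shears of $S_1$ define a map from the set of cusps of the universal cover of $M$ to $\mathbb P^1$. It is equivariant for a representation of the fibre group, and gives $\Delta_j$ the shape $x_j^2$ for $0<j<m$. Pulling back the volume of ideal tetrahedra gives an alternating 3-cocycle on the set of cusps. It is invariant under the fibre group and bounded by the volume $v_3$ of the regular ideal tetrahedron.

Suppose the lemma fails for infinitely many $m$. Average each cocycle over the first $m/N$ powers of the monodromy, and take a pointwise limit. The limit is invariant under $\pi_1M$ and bounded by $v_3$. Its sum over $\Delta_1,\dots,\Delta_N$ is at least $\mathrm{Vol}(M)+\epsilon$.

Map the universal cover of the compact core equivariantly to the set of cusps, sending each boundary plane to its cusp. The cocycle pulls back to a relative singular cocycle, whose value on the fundamental class is that same sum. Hence the sum is at most $v_3\|M,\partial M\|=\mathrm{Vol}(M)$ [Th], a contradiction. ∎

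Next we treat approximate periodic solutions, which may degenerate.

**Proposition 3.3.** Let $P=i$. Consider a sequence of points $x\in(\mathbb C^*\setminus\{\pm1\})^N$ along which the ratio of the two sides of (3.7) tends to $1$ for all $j\in\mathbb Z/N$. If $\liminf\mathcal V(x)\ge\mathrm{Vol}(M)$, then a subsequence converges to $((-1)^{\nu_j}x_j^0)_j$ for some $\nu\in\{0,1\}^N$ with $Q\nu$ even.

*Proof.* Pass to a subsequence converging in $(\mathbb P^1)^N$. Call $j$ degenerate if $z_j$ tends to $0$, $1$ or $\infty$. If no index is degenerate, (G3) shows that the limit shapes are those of the complete structure, and the claim follows. So suppose some index is degenerate. We show that $\lim\mathcal V<\mathrm{Vol}(M)$.

*Step 1: the neighbours of a nondegenerate index do not tend to $0$ or $\infty$.* Write $[h]_+=\max(h,0)$. The point $(\log|z|,\log|1-z|)$ always lies within bounded distance of the three rays
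$$\{(h,[h]_+-\varsigma):\ \varsigma\ge0,\ \varsigma h=0\}.$$
After passing to a subsequence, each degenerate index stays near one ray, and each other index stays near the origin.

A system of linear equations and inequalities that holds up to bounded error has an exact solution at bounded distance [Ho]. So, within bounded distance of $(\log|z_j|)_j$, there is a vector $h$ with
$$\tfrac12(Qh)_j=[h_j]_+-\varsigma_j,\qquad\varsigma_j\ge0,\qquad\varsigma_jh_j=0,$$
and with $h_j=\varsigma_j=0$ at all nondegenerate indices.

Let $\sigma_j=1$ if $\varphi_j=L$ and $\sigma_j=-1$ if $\varphi_j=R$. Put
$$G_j=\sigma_{j+1}h_{j+1}-[\sigma_{j+1}h_j]_+,\qquad G_j'=\sigma_jh_{j-1}-[\sigma_jh_j]_+ .$$
The equations become $G_j+G_j'=-2\varsigma_j$. If $G_j>0$, then $\sigma_{j+1}h_{j+1}>0$. Hence $\varsigma_{j+1}=0$ and
$$G_{j+1}=-G'_{j+1}=G_j+[-\sigma_{j+1}h_j]_+\ge G_j. \tag{3.8}$$
Periodicity then forces $\sigma_{j+1}h_j\ge0$ and $\sigma_jh_j>0$ for all $j$. This is impossible, since both letters occur. So all $G_j\le0$, and symmetrically all $G'_j\le0$. At a nondegenerate index we get $G_j=G_j'=0$, that is, $h_{j\pm1}=0$.

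*Step 2: the volume of a run.* Let $k<j<l$ be a maximal run of nondegenerate indices. By Step 1, $z_k=z_l=1$ in the limit, and (3.7) holds for $k<j<l$.

Suppose $\varphi_{k+1}\cdots\varphi_l$ contains both letters. On each boundary sphere in (G2), the folding edges have shear $\pi i$ modulo $2\pi i$. The other four edges become identified, and their shears add up to $0$ modulo $2\pi i$. So the limit shapes solve the edge equations of the link complement. By (G2) and (G3), the volume of the run is at most that of some admissible $\vartheta$ with $\vartheta_k=\vartheta_l=\pi$.

Suppose all the letters are $L$. Put $x_{k-1}=x_{l+1}=0$, so that $x_j^2-x_{j-1}x_{j+1}=1$ for $k\le j\le l$. Then $(x_{j-1}+x_{j+1})/x_j$ is constant. The boundary conditions make this constant a root of a Chebyshev polynomial, so it is real. Hence the $x_j$ are real and the run has volume zero. If all the letters are $R$, apply this to $1/x_j$.

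*Step 3.* Use the $\vartheta$ of Step 2 on the runs containing both letters, and put $\vartheta_j=\pi$ elsewhere. The inequality of (G1) at $j$ is automatic when $\vartheta_j=\pi$. We obtain a boundary point of $\mathcal A$ with volume at least $\lim\mathcal V$. By (G1), this is less than $\mathrm{Vol}(M)$. ∎

## 4. Asymptotics

In this section we prove a saddle point theorem for cyclic state sums and deduce Theorem 1.3. Decomposing an integration cycle into descending discs is the Picard–Lefschetz method [Ph], applied to Chern–Simons theory in [Wi]. The work here is to carry it out in the presence of the zeros and poles of $E$.

### 4.1. A saddle point theorem

Fix a symmetric integer $n\times n$ matrix $Q$, a vector $\beta\in\mathbb R^n$, and a class in $\mathbb C^n/\mathbb Z^n$. Let $b$ range over the vectors in this class with $b/r$ near $\beta$. Put
$$F(s)=q^{\frac12s^tQs+b\cdot s}\prod_jE(s_j),\qquad X_j=e^{2\pi is_j}.$$
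The ratio $\Lambda_j(X)=F(s+re_j)/F(s)$ is a monomial divided by $1-X_j^2$, and is independent of $r$ and $b$. Fix $\Xi\in(\mathbb C^*\setminus\{\pm1\})^n$ with all $\Lambda_j(\Xi)=1$, and consider
$$\mathcal Z=\sum_{s\bmod r,\ X=\Xi}F(s).$$

Write $s=rt$ and $x_j=e^{2\pi it_j}$, and set
$$\Psi_j(x)=\frac{e^{2\pi i\beta_j}\prod_ix_i^{Q_{ij}}}{1-x_j^2}.$$
A *solution* is a point of $(\mathbb C^*\setminus\{\pm1\})^n$ at which all $\Psi_j=1$. For a number $v_0>0$ we make the following assumption.

**(H)** Every sequence with $\Psi\to1$ and $\liminf\mathcal V\ge v_0$ has a subsequence converging to a solution. The Jacobian of $\Psi$ is invertible at all solutions with $\mathcal V\ge v_0$.

Near a point $t$ with no coordinate in $\frac12\mathbb Z$, put $\nu_j=\lfloor2\,\mathrm{Re}\,t_j\rfloor$. The *sheets* there are the functions
$$X^kq^{\frac12s^tQs+b\cdot s}\prod_jE(s_j-\nu_jr/2),\qquad k\in\mathbb Z^n .$$
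By (3.2), each has a holomorphic phase whose partial derivatives are logarithms of the $\Psi_j$. So at a solution $x$, exactly one sheet $F_x$ has a critical point. Let $I_x$ be the integral of $F_x\,ds$ over $r$ times a small disc of steepest descent through it.

**Proposition 4.1.** Assume (H). There are $v\ge v_0$, $\delta>0$ and constants $n_x$ such that, uniformly for $b/r$ near $\beta$,
$$\mathcal Z=\sum_{\mathcal V(x)=v}n_xI_x+O\big(e^{r(v-\delta)/4\pi}\big),$$
where the sum is over solutions. Moreover:

(a) Either $v=v_0$ or some $n_x\ne0$.

(b) If $\mathcal V(x)=v$ and $\mathrm{Im}\,x_j^2>0$ for all $j$, then $n_x=(F/F_x)(\Xi)$, the disc being oriented by $\mathrm{Re}\,t$.

### 4.2. Chains and levels

Let $\mathcal R=\mathbb C(X_1)\otimes\dots\otimes\mathbb C(X_n)$. By (3.1), the ratio $E(s_j)/E(s_j-\nu r/2)$ lies in $\mathcal R$ and is independent of $r$. Call $g\in\mathcal R$ *admissible* at $t$ if, for each $j$ with $t_j$ real,
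$$g\,E(s_j)/E\big(s_j-\lfloor2t_j\rfloor r/2\big)$$
is a Laurent polynomial in $X_j$. This condition is open in $t$, and persists when a real coordinate moves to the left.

The function
$$h(t)=\mathrm{Im}\,\mathrm{Li}_2(e^{4\pi it})+8\pi^2\lfloor2\,\mathrm{Re}\,t\rfloor\min(\mathrm{Im}\,t,0),$$
with the principal branch, extends continuously from $2\,\mathrm{Re}\,t\notin\mathbb Z$ to $\mathbb C$. For a Laurent polynomial $g$, let $\mathrm{trop}\,g$ be the maximum of $-8\pi^2k\cdot\mathrm{Im}\,t$ over the monomials $X^k$ of $g$. Extend this to quotients by subtraction. The *level* of $g$ is
$$\ell_g(t)=\sum_jh(t_j)-8\pi^2(Q\,\mathrm{Re}\,t+\beta)\cdot\mathrm{Im}\,t+\mathrm{trop}\,g .$$

On a compact set where $g$ is admissible, $gF$ is holomorphic at $s=rt$ for large $r$. As $r\to\infty$ and $b/r\to\beta$, it satisfies
$$|gF|\le\exp\Big(\frac r{4\pi}\big(\ell_g(t)+o(1)\big)\Big). \tag{4.1}$$
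This follows from (3.1) and (3.2). Near the zeros of $E$, use the first equation of (3.1) and bound the resulting Riemann sum of $\log|1-z|$ from above.

For every $g$, differentiation gives
$$\frac{\partial\ell_g}{\partial\,\mathrm{Re}\,t_j}=4\pi\log|\Psi_j|,\qquad\frac d{d\tau}\Big|_{\tau=0}\ell_g(\mathrm{Re}\,t+ie^\tau\mathrm{Im}\,t)=\ell_g-\mathcal V. \tag{4.2}$$
In particular, the level of $F_x$ at $x$ is $\mathcal V(x)$.

A *chain* is a finite sum of terms $\sigma\otimes g$, where $\sigma$ is a smooth simplex in $\mathbb C^n$ and $g$ is admissible on $\sigma$. We impose the relations
$$(\sigma+e_j)\otimes g=\sigma\otimes g\Lambda_j,$$
which respect admissibility and levels. The integral of an $n$-chain is $\sum\int_{r\sigma}gF\,ds$. It vanishes on a boundary once $r$ is large.

**Lemma 4.2.** There is an $n$-cycle $\Gamma$, independent of $r$ and $b$, whose integral is $\mathcal Z$ for all large $r$.

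*Proof.* Choose a generic $t_0\in(0,\frac12)$ and put $H=[t_0,t_0+1]$. We construct $n$-cycles $\Gamma_0,\dots,\Gamma_n$ made of product cells. In $\Gamma_k$, the factors with $j>k$ are $t_0$ or $H$, and $X_j$ is set equal to $\Xi_j$. Admissibility is required in the first $k$ variables.

The value of a cell is zero unless all its factors are one-dimensional. In that case we integrate in the first $k$ variables, and sum over the points of $\mathcal Z$ with $\mathrm{Re}\,s_j\in rH$ in the others. The chain $\Gamma_0=H^n\otimes1$ is a cycle because $\Lambda_j(\Xi)=1$, and its value is $\mathcal Z$.

Given $\Gamma_{k-1}$, restore the variable $X_k$ and put
$$\widetilde\Gamma=\frac{1-X_k^2}{1-\Xi_k^2}\,\Gamma_{k-1}.$$
This is admissible in the variable $k$. The coefficients of $\partial\widetilde\Gamma$ vanish at $X_k=\Xi_k$, since $\Gamma_{k-1}$ is a cycle. Thicken $\widetilde\Gamma$ by the segment $[-i,i]$ in the variable $k$, and define
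$$\Gamma_k=\pm\,\partial\Big(\frac{X_k}{X_k-\Xi_k}\,\widetilde\Gamma\times[-i,i]\Big).$$
This is a cycle. It is admissible, because the new pole cancels on the cells that meet the real $t_k$-axis. By Cauchy's theorem in the first $k-1$ variables and the residue theorem in the $k$-th, it has the same value as $\Gamma_{k-1}$ for the appropriate sign. Take $\Gamma=\Gamma_n$. ∎

Apart from cells on which some $\mathrm{Re}\,t_j\equiv t_0$, the cycle $\Gamma$ equals
$$\prod_j\big((H-i)-(H+i)\big)\otimes\prod_j\frac{1-X_j^2}{1-\Xi_j^2}\,\frac{X_j}{X_j-\Xi_j}. \tag{4.3}$$

### 4.3. Proof of Proposition 4.1

**Lemma 4.3.** Let $a\ge v_0$, and let $\mathcal N$ be a neighbourhood of the solutions with $\mathcal V=a$. For all small $\epsilon>0$, every cycle of level less than $a+\epsilon$ is homologous to one whose level is less than $a+\epsilon$ everywhere, and less than $a-\epsilon$ outside $\mathcal N$.

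*Proof.* Take a smaller neighbourhood $\mathcal N'$. We claim that for some $\delta>0$, every point outside $\mathcal N'$ satisfies one of the following:

1. $|\log|\Psi_j||\ge\delta$ for some $j$, the value $\infty$ included.
2. For some $j$, $\mathrm{dist}(t_j,\frac12\mathbb Z)\ge\delta$ and $|\arg\Psi_j|\ge\delta$.
3. $|\mathcal V-a|\ge3\delta$.

Otherwise there is a sequence outside $\mathcal N'$ with $\mathcal V\to a$ and all $|\Psi_j|\to1$. After passing to a subsequence, $\arg\Psi_j\to0$ unless $x_j^2\to1$. In the latter case we rotate the small number $1-x_j^2$ so that $\Psi_j\to1$. This changes the other $\Psi_i$ by factors tending to $1$, and contradicts (H).

We use one move for each alternative. Fix a smooth odd function $\psi$, positive on $(0,\infty)$ and equal to $1$ on $[1,\infty)$.

*Horizontal move.* Flow along $-\sum_j\psi(\log|\Psi_j|)\,\partial/\partial\,\mathrm{Re}\,t_j$. Near $t_j\in\frac12\mathbb Z$ the $j$-th component is $-1$. So the field is smooth, and a real coordinate crosses $\frac12\mathbb Z$ only to the left. Admissibility is therefore preserved. By (4.2) no level increases, and levels drop at a definite rate where (1) holds.

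*Vertical moves.* Fix $j$. Consider a chart in which $\mathrm{Re}\,t$ lies in a small cube. If the $j$-th side of the cube meets $\frac12\mathbb Z$, require also $\mathrm{Im}\,t_j>0$, or else $\mathrm{Im}\,t_j<0$. Fix a value $\nu$ of $\lfloor2\,\mathrm{Re}\,t_j\rfloor$ on the chart, and a cutoff function $\rho$ supported in it. Subdivide so that every simplex meeting the support of $\rho$ lies in the chart.

On such a simplex, expand $g=\sum_kg_k$, where $g_k$ is $X_j^kE(s_j-\nu r/2)/E(s_j)$ times a function of the other variables. The sum is finite if the simplex meets $\mathrm{Im}\,t_j=0$. Otherwise we expand at $X_j=0$ or $X_j=\infty$, according to the sign of $\mathrm{Im}\,t_j$. The expansion is linear and compatible with faces.

Each $g_k$ is admissible and has $\ell_{g_k}\le\ell_g$. Its level is smooth in $t_j$, with
$$\frac{\partial\ell_{g_k}}{\partial\,\mathrm{Im}\,t_j}\in-4\pi(\arg\Psi_j+2\pi\mathbb Z).$$
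Truncate all expansions at a common order, so large that the tails have negative level. Leave the tails in place. Move the $k$-th term along $-\rho\,\psi(\partial\ell_{g_k}/\partial\,\mathrm{Im}\,t_j)\,\partial/\partial\,\mathrm{Im}\,t_j$, a field that depends only on $k$. This produces a homologous cycle and raises no level.

Choose finitely many such moves so that, for each $j$, the sets $\rho=1$ cover $\{\mathrm{dist}(t_j,\frac12\mathbb Z)\ge\delta/2\}$ with a positive Lebesgue number. On that region $\Psi_j/|\Psi_j|$ is uniformly continuous. So near a point satisfying (2), one of the moves lowers all terms other than the tails at a definite rate.

*Radial move.* Flow along $\rho\sum_j\mathrm{Im}\,t_j\,\partial/\partial\,\mathrm{Im}\,t_j$. Now $\rho$ vanishes where $|\mathcal V-a|\le\delta$, satisfies $\rho\cdot(\mathcal V-a)\ge0$, and equals $\pm1$ where $|\mathcal V-a|\ge2\delta$. Admissibility is preserved. By (4.2), a level in $[a-\delta,a+\delta]$ does not increase, and drops at rate at least $\delta$ where $\rho=\pm1$. A lower level cannot rise past $a-\delta$.

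Apply the moves in this order, each for a small time $\tau$. Since $D$ is continuous on $\mathbb P^1$, they change $\mathcal V$ by a uniformly small amount. A point that meets $\mathcal N'$ during the horizontal move ends in $\mathcal N$. Any other point satisfies (1) throughout that move, or satisfies (2) or (3) at some moment of it. In each case its level drops by a fixed multiple of $\tau$, or ends at most at $a-\delta$. Take $\epsilon$ small compared with $\tau$. ∎

*Proof of Proposition 4.1.* Let $v$ be the infimum of the maximal levels of the cycles homologous to $\Gamma$. If it is less than $v_0$, replace it by $v_0$ and take all $n_x=0$.

Otherwise apply Lemma 4.3 with $a=v$, taking $\mathcal N$ well inside disjoint Morse balls around the solutions with $\mathcal V=v$. In each ball, expand the coefficients in all variables, as sums of sheets and tails of negative level. The sheets other than $F_x$ have gradients bounded away from zero. Moving each of them along its own gradient, as in a vertical move, brings them below $v-\epsilon$ when $\epsilon$ is small.

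The coefficient of $F_x$ is an ordinary cycle of the ball relative to the set where the level is less than $v-\epsilon$. By the Morse lemma it is homologous to a multiple $n_x$ of the descending disc. So $\Gamma$ is homologous to the sum of these multiples and a fixed chain of level less than $v-\epsilon$. The expansion now follows from (4.1). Some $n_x$ is nonzero by the definition of $v$, which gives (a).

For (b), let $\Pi$ be the plane through $x$ on which $\mathrm{Re}\,t$ is constant. Near $\Pi$, every admissible coefficient expands in the sheets at $x$. Take the coefficient of $F_x$ and intersect with $\Pi$. This number depends only on the homology class of a cycle.

Since $\mathrm{Im}(z_j/(1-z_j))>0$ on $\Pi$, the level of $F_x$ is strictly convex there, with minimum $v$ at $x$. So only the disc at $x$ contributes, and the number is $n_x$.

On the other hand, we can compute it from (4.3). The two expansions of $X_j/(X_j-\Xi_j)$ differ by $\sum_{k\in\mathbb Z}(X_j/\Xi_j)^k$. Multiplying a Laurent polynomial by this series and taking the constant term evaluates it at $\Xi_j$. The number is therefore $(F/F_x)(\Xi)$. ∎

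### 4.4. Proof of Theorem 1.3

Apply Proposition 4.1 to $T_d(\xi)$, with $d/r$ near $\frac14$ and $v_0=\mathrm{Vol}(M)$. The logarithmic Jacobian of $\Psi$ is $Q+2\,\mathrm{diag}(z_j/(1-z_j))$. At the complete structure its imaginary part is positive definite, so it is invertible. Together with Proposition 3.3, this gives (H) and $v=\mathrm{Vol}(M)$.

The sheet at $x^0$ is $F$ itself. The sheet at $(-1)^\nu x^0$ is a constant multiple of $F(s-\nu r/2)$. Hence
$$T_d(\xi)=\gamma_\varphi r^{-N/2}I_{x^0}\sum_{Q\nu\text{ even}}c_\nu(\xi)+O\big(e^{r(v-\delta)/4\pi}\big),$$
where $c_\nu(\xi)$ is the value of $F(s)/F(s-\nu r/2)$ at $X_j=-\xi_j$. Thus $c_0=1$. By (3.1), up to a factor independent of $\xi$,
$$c_\nu(\xi)=\prod_j\xi_j^{(Q\nu)_j/2}(1-\xi_j)^{-\nu_j}.$$

Now $1-\xi_j$ equals $-\xi_{j-1}$ if $\varphi_j=L$, and $\xi_j/\xi_{j-1}$ if $\varphi_j=R$. So $c_\nu$ is a monomial, with the following exponents.

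| $\varphi_j\varphi_{j+1}$ | exponent of $\xi_j$ |
|---|---|
| $LL$ | $(\nu_{j-1}-\nu_{j+1})/2$ |
| $RR$ | $(\nu_{j+1}-\nu_{j-1})/2$ |
| $LR$ | $(\nu_{j-1}+\nu_j+\nu_{j+1})/2$ |
| $RL$ | $-(\nu_{j-1}+\nu_j+\nu_{j+1})/2$ |

These exponents are integers. If $\nu\ne0$, the recursion $Q\nu\equiv0\pmod 2$ forbids two consecutive zeros in $\nu$. The exponents are then $0,0,1,-1$, which are those of $\lambda(\xi)$. By (2.7), every $\nu\neq0$ drops out of (2.6), and
$$\chi_d=\gamma_\varphi r^{-N/2}I_{x^0}+O\big(e^{r(v-\delta)/4\pi}\big).$$

Substitute $s_j=rt_j+\frac12$. Up to a real constant, (3.5) becomes $r^2(\frac12t^tQt+\beta\cdot t)$, where $\beta$ now corresponds exactly to $P=q^d$. By (3.2), the saddle point is the solution of the logarithmic equations near $x^0$. By Section 3.3 it gives the shapes of $M_\theta$, since $2\eta=i\theta$. Its level is $\mathrm{Vol}(M_\theta)$, which exceeds $v-\delta/2$ for small $\theta$. The Hessian of $\log F$ is $2\pi ir\big(Q+2\,\mathrm{diag}(z_j/(1-z_j))\big)$ to leading order. The saddle point formula and Proposition 2.2 finish the proof. ∎

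### 4.5. The case of $LR$

Here $Q$ is the identity matrix, $\xi^\pm=(-1\pm\sqrt5)/2$ and $\lambda(\xi)=\xi+2$. At the complete structure $z_1=z_2=e^{\pi i/3}$, and the determinant is $-3$. The constant in Theorem 1.3 tends to $1/\sqrt3$, which is the longitudinal 1-loop invariant of the figure-eight knot given in [GY].

## 5. Descendants and the upper bound

In this section we prove Theorem 1.4. The proof of Proposition 3.3 needs $P=i$, so we cannot verify (H) for the other colours. Instead we bound a long power of the intertwiner. We compare it with its descendants, obtained by shifting the linear term $b$. For generic shifts, (H) is automatic.

### 5.1. A Laurent property

Let $\mathcal T$ be the ring of integer Laurent polynomials in $A,P,U,V$, with $VU=A^2UV$. For each $r$ and $d$ it acts on every $W_\xi$. The next lemma is a form of the quantum Laurent phenomenon [BZ].

**Lemma 5.1.** Let $B_d$ be a word in $L$ and $R_d$. For each $Y\in\{1,U,Y_+,Y_-\}$ there is $Y^B\in\mathcal T$ with
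$$B_{d+1}Y=Y^BB_d .$$
At $A=1$ and $P\ne\pm i$, the polynomials $1^B$ and $U^B$ have no common zero in $(\mathbb C^*)^2$.

*Proof.* Conjugation by $L$ fixes $K$ and sends
$$U\mapsto AY_+,\qquad Y_-\mapsto-AU,\qquad Y_+=UK+Y_-\mapsto AY_+K-AU .$$
Let $\mathcal T_0\subset\mathcal T$ be generated over $\mathbb Z[A^{\pm1},P^{\pm1}]$ by $K$, $K'$ and $K'^+$. By (2.1), it is normalized by $L^{\pm1}$. Solving (2.1) for $K'^\pm$ shows that $J_d$ exchanges them, as it exchanges $K$ and $K'$. So $J_d$ also normalizes $\mathcal T_0$.

Let $\mathcal T_1$ be spanned by the products $a_{d+1}Ya'_d$, where $a,a'\in\mathcal T_0$ and $Y$ is one of the four generators. The map $Y\mapsto J_{d+1}YJ_d^{-1}$ permutes these generators up to units. The formulas above show that conjugation by $L^{\pm1}$ preserves $\mathcal T_1$. Hence $Y\mapsto B_{d+1}YB_d^{-1}$ is a bijection of $\mathcal T_1$, which proves the first claim.

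At $A=1$, surjectivity shows that the four $Y^B$ generate the unit ideal. The relations $UK=Y_+-Y_-$ and $1\cdot K'=PY_-+P^{-1}Y_+$ show that $(P+P^{-1})Y_\pm^B$ lies in the ideal $(1^B,U^B)$. ∎

Suppose $B$ has length $m$. Since $B_dUB_d^{-1}=(1^B)^{-1}U^B$, the ratio $U^B/1^B$ at $A=1$ is the coordinate $x_0$, viewed through (3.6) as a function of $(x_m,w_m)$.

This function depends on $w_m$. Indeed, let $w_m\to\infty$ with $x_m$ fixed and generic, and let $h_j$ be the order of growth of $x_j$. In the notation of Proposition 3.3, $G'_m>0$. The backward version of (3.8) gives $G'_1>0$, so $h_0\ne0$.

### 5.2. A large generic column

Suppose Theorem 1.4 fails. We pass to subsequences of $r$ freely. Say that a sequence has *rate at least $a$* if its size is eventually at least $e^{ra/4\pi}$.

Let $B_d=\varphi_m\circ\dots\circ\varphi_1$ act on $W_{\xi^+}$, where $m$ is a multiple of $N$. By (3.3), its entry $(s_m,s_0)$ is a state sum in $s_1,\dots,s_{m-1}$, multiplied by end factors of size $O(e^{C_0r/4\pi})$. The constant $C_0$ does not depend on $m$.

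The spectral radius of $B_d$ is at least $(|\chi_d|/r)^{m/N}$. By Lemma 3.2, we can therefore fix $m$ and $v_1>0$ with two properties:

- Every solution of (3.7) of length $m$ has volume at most $v_1$.
- Some column $f=B_d\delta_{s_0}$ has rate at least $v_1+C_0+4$.

From now on, constants may depend on $m$. Assume that $q^d$ and $q^{s_0-1/2}$ converge, to $P$ and $x_0$. By Lemma 5.1,
$$pf=0,\qquad p=U^B-q^{s_0-1/2}\,1^B .$$
We write $p(x,w)$ for the limit of this polynomial.

We may assume that $(P,x_0)$ is generic. To see this, apply Lemma 5.1 with $Y=1,Y_+,Y_-$. It expresses the column $(d,s_0)$ as a bounded operator applied to the column $(d-1,s_0)$. It does the same for at least one of the columns $(d-1,s_0\pm1)$, since $1+x_0$ and $1-x_0$ are not both small. Iterating at most $\epsilon r$ times reaches an open set of limits $(P,x_0)$ and loses at most a factor $C^{\epsilon r}$. So $f$ still has rate at least $v_1+C_0+3$.

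Let $\mathcal Y$ be the finite set of polynomials $1^{B'}$ and $U^{B'}$, where $B'=\varphi_m\circ\dots\circ\varphi_{j+1}$ and $0<j<m$. Choose a curve $\mathcal X$ in the $(x_m,w_m)$-plane outside which no member of $\mathcal Y$ vanishes and the backward orbit $x_{m-1},\dots,x_0$ is defined in $\mathbb C^*$.

The pencil $p=0$ has no base points, and $x_0$ depends on $w_m$. So for generic $(P,x_0)$, the curve $p=0$ meets $\mathcal X$ in a finite set and contains no line $x=\text{const}$.

### 5.3. Descendants

For $k\in\mathbb N^{m-1}$, insert $k_j$ factors between the letters $\varphi_j$ and $\varphi_{j+1}$. Use the factor $U$ if $\varphi_{j+1}=L$, and the factor $1$ if $\varphi_{j+1}=R$. Each factor raises $d$ by one in all later letters. Let $g_k$ be the column $s_0$ of the resulting operator. It has two descriptions.

First, Lemma 5.1 moves the factors to the left, one at a time. So $g_k$ is obtained from $f$ by applying $|k|=\sum k_j$ members of $\mathcal Y$, with $d$ shifted by at most $|k|$.

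Second, $g_k(s_m)$ is a state sum as in Section 4.1, multiplied by end factors. By (3.3), $b_j$ has changed by $\pm k_j$ plus a combination of the $k_i$ with $i<j$. So the limits of $k/r$ produce an open set of vectors $\beta$.

Outside a hypersurface of its target, the algebraic map
$$x\mapsto\Big(\prod_ix_i^{Q_{ij}}/(1-x_j^2)\Big)_j$$
is a finite unramified covering, possibly empty. Hence (H) holds for every $v_0$ unless $e^{2\pi i\beta}$ lies on a fixed hypersurface.

Choose positive vectors $\alpha^{(i)}\to0$ such that, for $k=\lfloor r\alpha^{(i)}\rfloor$, this excludes only finitely many limits $x_m$ on the unit circle. Their number is bounded, so we may assume that these finite sets converge. Let $\mathcal B$ consist of their limit points, the points $\pm1$, and the $x$-coordinates of $\{p=0\}\cap\mathcal X$.

### 5.4. Localization

We first find a large value of $f$ away from $\mathcal B$. Let $s_*$ maximize $|f|$, with limit $x_*$. Choose $\rho>0$ such that $p(x_*,w)\neq0$ on $|w|=\rho$. Consider functions supported in $|s-s_*|\le\epsilon r$, with the $\ell^2$-norm weighted by $\rho^{s_*-s}$. For small $\epsilon$, the operator $p$ is bounded below on them, by comparison with the constant coefficient operator $p(x_*,V)$.

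Apply this to the restriction of $f$. Since $pf=0$, we find that $|f|\ge C^{-\epsilon r}\max|f|$ at a point within bounded distance of $s_*\pm\epsilon r$. Choose $\epsilon$ small, with both limits outside $\mathcal B$. We obtain a closed arc $I$ disjoint from $\mathcal B$, and points tending to its centre where $|f|\ge e^{-r}\max|f|$ and $f$ has rate at least $v_1+C_0+2$.

Choose a smooth function $\phi(t)\le0$ on the circle $x=e^{2\pi it}$, equal to $0$ near the centre of $I$ and at most $-2$ outside $I$. Use the norm
$$\|g\|^2=\sum_se^{2r\phi(\mathrm{Re}\,s/r)}|g(s)|^2 .$$
The operators $U^{\pm1},V^{\pm1}$ and their adjoints are bounded and commute up to $O(1/r)$. Hence any sequence of nonzero vectors $g$ has a subsequence with a limit probability measure $\mu$ on the torus
$$\mathbb T=\{|x|=1,\ |w|=e^{-\phi'(t)}\}.$$
This means that $\|a(U,V)g\|^2/\|g\|^2\to\int|a|^2d\mu$ for all Laurent polynomials $a$ in $w$ with coefficients continuous in $x$.

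**Lemma 5.2.** There are $c,C>0$ such that, for small $\epsilon$, large $r$ and $|k|\le\epsilon r$,
$$\|g_k\|\ge c^{|k|}\|f\|,\qquad\|pg_k\|\le C\sqrt\epsilon\,\|g_k\|,$$
and the part of $g_k$ outside $I$ has norm $o(\|g_k\|)$.

*Proof.* Over $I$, the polynomial $p$ has no common zero with any $Y\in\mathcal Y$. Passing to limit measures gives a constant $c>0$ with the following property. If $pg$ and the part of $g$ outside $I$ have norm at most $c\|g\|$, then $\|Yg\|\ge c\|g\|$.

Let $g=\Pi f$, where $\Pi$ is a product of $l\le M=\lfloor\epsilon r\rfloor$ members of $\mathcal Y$. Assume that $\|g\|\ge c^l\|f\|$. By induction on $l$, it suffices to prove the other two estimates for $g$.

The part of $g$ outside $I$ has norm at most $\sqrt r\,C^le^{-r}\|f\|$. This is $o(\|g\|)$ for small $\epsilon$.

Since $pf=0$, we have $p^Mg=(\mathrm{ad}\,p)^M(\Pi)f$. For a Laurent polynomial of degree $e$, the commutator with $p$ multiplies the sum of the moduli of the coefficients by at most $Ce/r$, and raises the degree by at most $C$. All degrees here are $O(\epsilon r)$. Therefore
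$$\|p^Mg\|\le(C\epsilon)^M\|g\| .$$

Put $a_i=\|p^{i+1}g\|/\|p^ig\|$. Then $a_i\le C\epsilon$ for some $i<M$. By the Cauchy–Schwarz inequality, $a_i\le\|p^*g'\|/\|g'\|$ for $g'=p^{i+1}g$. Since $[p,p^*]=O(1/r)$, this gives
$$a_i^2\le a_{i+1}^2+C/r .$$
Summing, we get $a_0^2\le C^2\epsilon^2+C\epsilon$. ∎

### 5.5. Proof of Theorem 1.4

Fix a small $\epsilon$ and an index $i$ with $\sum_j\alpha^{(i)}_j<\epsilon$. Let $g=g_k$ for $k=\lfloor r\alpha^{(i)}\rfloor$, and let $\mu$ be a limit measure of $g$. By Lemma 5.2, $\|g\|$ has rate at least $v_1+C_0+1$, the measure $\mu$ is supported over $I$, and $\int|p|^2d\mu\le C\epsilon$.

Each solution of the saddle point equations of $g(s_m)$ has an *endpoint* $(x_m,w_m)$, given by (3.6) with the shifted value of $P$. The endpoint determines the solution by backward recursion. By (3.3), replacing $s_m$ by $s_m+1$ multiplies the contribution of that solution to $g$ by $w_m+o(1)$.

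We claim that every $(x,w)$ in the support of $\mu$ is the endpoint of a solution of volume at least $v_1+\frac14$.

Choose $v_0\in(v_1+\frac14,v_1+\frac12)$ that is not the volume of a solution over $x$. For $x'$ near $x$, put
$$\varpi(x',w)=\prod(w-w_m),$$
the product being over the solutions with $x_m=x'$ and volume above $v_0$. Its coefficients are continuous in $x'$.

Take any sequence $s_m$ with limit $x'$, and apply Proposition 4.1. There are two cases, for bounded integers $l$:

- We have $g(s_m+l)=O(e^{r(v_0+C_0)/4\pi})$. This is exponentially small compared with $\|g\|$.
- We have $g(s_m+l)=\sum a(r)\,(w_m^l+o(1))$, a finite sum over distinct roots $w_m$ of $\varpi$, each with its own coefficient $a(r)$.

In the second case, the Vandermonde determinant shows that $\varpi(U,V)g$ at $s_m$ is $o(1)$ times the maximum of $|g|$ over a bounded number of neighbouring points. The sequence $s_m$ was arbitrary, so these estimates are uniform near $x$. Summing their squares shows that $\varpi$ vanishes on the support of $\mu$ near $x$. This proves the claim.

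Choose $(x,w)$ in the support of $\mu$ with $|p(x,w)|^2\le C\epsilon$, and let $\epsilon\to0$. These points accumulate at a point of $\mathbb T$ over $I$ where $p=0$. That point is not on $\mathcal X$, so the backward recursion is continuous there, both in the endpoint and in $\beta$. The corresponding solutions therefore accumulate at a solution of (3.7) of length $m$ and volume at least $v_1+\frac14$.

This contradicts the choice of $v_1$. Theorem 1.4 follows, and with it Theorem 1.2. ∎
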